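\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\renewcommand{\O}{\mathcal O}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\title{\Large\bf A CARTAN--THULLEN THEOREM FOR\\ SINGULAR STEIN SURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We estimate the boundary distance of holomorphic hulls, uniformly over all Stein open sets in the regular part of a bounded piece of a normal Stein surface. The singularities are arbitrary. The estimate gives uniform bounds in the Nullstellensatz and implies the Behnke--Stein theorem for Stein spaces of dimension two.
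\end{abstract}

\section{Introduction}

Let $X$ be a normal Stein surface, closed in $\C^n$, let $D$ be a Stein open subset of $X$, and let $K\subset D$ be compact. We put
$$
\widehat K_D=\{x\in D\,;\,|f(x)|\le\max_K|f|\text{ for all }f\in\O(D)\},
\qquad d_D(K)=\dist(K,X\setminus D).
$$
When $D$ is a hyperconvex manifold, $\widehat K_D$ is the set where the unregularized relative extremal function of $K$ equals $-1$. By the theorem of Poletsky \cite{P} and Rosay \cite{R}, it consists of the points at which one can centre analytic discs with nearly all of their boundary arbitrarily near $K$. Edigarian and Sigurdsson \cite{ES} developed this description for Borel sets in manifolds.

How close to $\partial D$ can such a centre be? If $X=\C^2$, we can translate the discs, and the answer is the theorem of Cartan and Thullen \cite{CTh},
$$
d_D(\widehat K_D)=d_D(K).
$$
Its strength is that it does not involve the shape of $D$. A singular point, on the other hand, cannot be moved by any holomorphic flow. The lack of a suitable boundary distance is singled out in Col\c toiu's survey \cite{C} as the main difficulty in the Levi problem on singular spaces.

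Our main result is that a bound independent of $D$ holds at every normal surface singularity. Given $U\Subset X$ and $\varepsilon>0$, there is a constant $C$ such that
\begin{equation}\label{main}
d_D(\widehat K_D)\ge\exp\big(-C\,d_D(K)^{-\varepsilon}\big)
\end{equation}
for all Stein open sets $D\subset U\setminus\Sing X$ and all compact $K\subset D$. (See Th.~\ref{th:main}.) Singular points may lie on $\partial D$, and $\partial D$ is not assumed to have any regularity. In contrast with the classical theorem, no estimate of this kind holds for Stein Riemann domains. (See Example~\ref{ex}.)

The closest earlier work concerns the union problem, which asks whether an increasing union of Stein open subsets of a Stein space is Stein. This is true in $\C^n$ by Behnke and Stein \cite{BS}, and in Stein manifolds by Docquier and Grauert \cite{DG}. Andreotti and Narasimhan \cite{AN} proved that a locally Stein open subset of a Stein space with isolated singularities is Stein, so in that case the question is local at the singular points. A positive answer was claimed in \cite{A}, but the later survey \cite{C} lists the problem as open and states the two-dimensional case as Conjecture~2. Col\c toiu and Tib\u ar \cite{CT} showed that increasing unions in Stein surfaces have the disc property, which concerns discs with their whole boundary in a fixed compact set. The conjecture follows from (\ref{main}). (See Cor.~\ref{cor:union}.) So does a bound, independent of $D$, for solutions of $\sum a_if_i=1$ when the $f_i$ vanish simultaneously only at singular points. (See Cor.~\ref{cor:null}.)

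In Section 2 we construct a plurisubharmonic substitute for the boundary distance on a resolution of $X$. It reduces (\ref{main}) to showing that a hull cannot come very close to a singular point and then turn back.

In Section 3 we suppose that a hull does so. We replace its analytic discs by a current $g\Theta$, where $\Theta$ is a K\"ahler form solving a Monge--Amp\`ere equation and $g$ is a Green potential for $\Theta$. The description of hulls by currents is due to Duval and Sibony \cite{DS}, and the use of the potential theory of closed positive currents to Fukushima and Okada \cite{FO}.

In Sections 4 and 5 we integrate concave functions of $g$ against $\Theta$ along curves transversal to the exceptional divisor. The integrals are plurisuperharmonic, and they can be patched over an arbitrary resolution graph. The resulting function contradicts the local maximum principle on the complement of a Stein set. Section 6 contains the proof of (\ref{main}) and its consequences.

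\section{A plurisubharmonic boundary distance}

We write psh for plurisubharmonic, $dd^c=\frac i\pi\partial\bar\partial$, and $t_+=\max(t,0)$. A closed set $F$ has the {\it local maximum property} in an open set if no strictly psh function, defined near a point of $F$ in that open set, has a local maximum on $F$ at that point. The complement of a Stein open subset of a smooth surface has this property \cite{Sl}. If $D$ is a Stein manifold, then $\widehat K_D$ has it outside $K$ \cite{R2}.

Fix $U\Subset X$ and a resolution $\sigma$ of a relatively compact Stein neighbourhood of $\overline U$, with exceptional divisor $E=\bigcup E_k$. We work on a relatively compact neighbourhood $M$ of $E\cup\sigma^{-1}(\overline U)$, and all data are chosen near $\overline M$. After further blow-ups, the $E_k$ are smooth and cross normally, two of them meet at most once, and each meets another one.

Let $y_k=-\log|s_k|\ge1$, where $s_k$ is the canonical section of $\O(E_k)$. We choose the metrics so that each {\it corner} $E_i\cap E_j$ has a coordinate bidisc $\{|z_i|,|z_j|<e^{-2}\}$ on which $y_i=-\log|z_i|$, $y_j=-\log|z_j|$, and the other $y_k$ are constant. These bidiscs are disjoint, and outside them all but the largest of the $y_k$ are bounded. Since $E$ is exceptional, there is a function
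$$
y=\sum a_ky_k+(\text{a smooth function})\ge2,\qquad a_k>0,
$$
such that $\theta=-dd^cy$ extends to a K\"ahler form on $M$. We call $y$ the {\it depth}. On $M\setminus E$ we put
$$
\omega=\theta+\sum dy_k\wedge d^cy_k,\qquad \gamma=\theta/y+\omega/y^2 .
$$
Distances on $M\setminus E$ refer to $\omega$, and $\delta_D=\min(1,\dist_\omega(\cdot,\partial D))$. The positive constants $c,C$ and those implied by $\lesssim$ and $\asymp$ depend only on these data, unless we say otherwise.

In a coordinate bidisc where $E$ is a union of axes, we replace each coordinate which vanishes on a component of $E$ by its logarithm. In these {\it logarithmic charts} $(t_1,t_2)$, the form $\omega$ is uniformly equivalent to the Euclidean metric, and transition maps have bounded derivatives. We have $|dy|,|dy_k|\lesssim1$ and $\pm dd^cy_k\lesssim\theta$. A smooth form on $M$ whose pull-back to $E_k$ vanishes has norm $\lesssim e^{-y_k}$. In a corner bidisc, every smooth form of positive degree has norm $\lesssim e^{-\min(y_i,y_j)}$. Finally, for small $c$, the function $\ell=\log y+\sum\log(y+cy_k)$ satisfies
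\begin{equation}\label{ell}
-dd^c\ell\gtrsim\gamma .
\end{equation}

The following is a variant of Oka's lemma in the manner of Takeuchi \cite{T}. The point is that we lose only a power of $y$.

\begin{theorem}\label{th:oka}
Every Stein open set $D\subset M\setminus E$ has a continuous psh function $u_D$ with
$y^{-C}/\delta_D\lesssim u_D\lesssim1/\delta_D$.
\end{theorem}

\begin{proof}
Consider the metric $P=\theta+\sum y_k^{-2}dy_k\wedge d^cy_k$. For a constant vector $v\neq0$ in a logarithmic chart and a tangent vector $\xi$, we claim that
\begin{equation}\label{curv}
\big|d\log|v|_P\big|\lesssim1,\qquad
dd^c\log|v|_P\,(\xi)\lesssim\frac{|\langle\xi,v\rangle_P|^2}{|v|_P^2}+\gamma(\xi).
\end{equation}
This is clear where $y$ is bounded. At any other point, let $t_1$ belong to the component $E_i$ with the largest $y_i$. Put $r=y_j$ if $t_2$ belongs to $E_j$, and $r=1$ otherwise. Then $P\asymp y^{-2}|dt_1|^2+r^{-2}|dt_2|^2$. Up to terms which are $O(e^{-cy})$ together with their derivatives, the coefficients are as follows. First, $P_{11}=cy_i^{-2}$. At a corner, $P_{12}=0$ and $P_{22}=cr^{-2}+ae^{-2r}$. Elsewhere, $P_{12}=ay_i^{-2}$ and $P_{22}=a'+a''y_i^{-2}$. Here $a,a',a''$ are smooth across $E$. This gives the first estimate in (\ref{curv}), and also
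$$
|dd^cP_{11}(\xi)|\lesssim\frac{\gamma(\xi)}{y^2},\qquad
|dd^cP_{12}(\xi)|\lesssim\frac{\gamma(\xi)}{yr},\qquad
|dd^cP_{22}(\xi)|\lesssim\frac{|\xi_2|^2}{r^4}+\frac{\gamma(\xi)}{r^2}.
$$
Thus $dd^c|v|_P^2(\xi)\lesssim r^{-4}|\xi_2v_2|^2+\gamma(\xi)|v|_P^2$. All terms of $\langle\xi,v\rangle_P$ except $P_{22}\xi_2\bar v_2$ are $\lesssim\gamma(\xi)^{1/2}|v|_P$, so the second estimate follows.

Take finitely many charts, each with an inner and a middle concentric bidisc, so that the inner ones cover $\overline M$. In chart number $a$, choose a smooth $\eta_a$ with values in $[-1,0]$, equal to $0$ on the inner bidisc and to $-1$ near the boundary of the middle one. For $p\in D$ in the middle bidisc, let $d_a(p)$ be the least $|v|_{P(p)}$ such that $p+v$ is outside $D$ or outside the chart. Put
$$
x_a=-\log d_a-C_1\ell+\eta_a/y^2-C_2,\qquad u_D=\exp\max(0,\max_ax_a),
$$
where $C_1\ge4$ and then $C_2$ are chosen large. Since $\delta_D/y\lesssim d_a\lesssim\delta_D$, the required bounds hold.

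Where $x_a\ge-1$ we have $d_a\lesssim e^{-C_2}y^{-C_1}$. A change of chart alters $v$ by $O(|v|_\omega^2)$, so $|\log(d_a/d_b)|\lesssim y^2d_a$ there, and this is less than $1/(2y^2)$. Hence $x_a$ does not contribute to the maximum near the boundary of its middle bidisc. It remains to prove that $e^{x_a}$ is psh where $x_a>-1$.

Let a smooth function $\varphi$ touch $x_a$ from above at $p_0$, and let $v$ realize $d=d_a(p_0)$. Let $R(p)$ be the radius of the largest disc $\zeta\mapsto p+\zeta v$ which lies in $D$ and in the chart. By Hartogs' theorem, $-\log R$ is psh. Also $d_a\le R|v|_P$, with equality at $p_0$. So at $p_0$,
$$
dd^c\varphi\ge-dd^c\log|v|_P+(cC_1-C)\gamma .
$$
Moreover, $d_a(p)\le|p_0+v-p|_{P(p)}$, with equality at $p_0$. Comparing first derivatives, we get
$$
|\langle\xi,v\rangle_P|^2/|v|_P^2\lesssim d^2|\partial\varphi(\xi)|^2+C_1^2d^2|\xi|^2_\omega
\lesssim d^2|\partial\varphi(\xi)|^2+\gamma(\xi).
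$$
Now (\ref{curv}) gives $dd^c\varphi+d\varphi\wedge d^c\varphi\ge0$ at $p_0$. Thus every upper test function of $e^{x_a}$ has a nonnegative Levi form, and $e^{x_a}$ is psh.
\end{proof}

\begin{corollary}\label{cor:sep}
Let $D$ be as above and let $K\subset A\subset D$ be compact. If $A$ has the local maximum property outside $K$ and $\delta_D\ge\delta$ on $K$, then $\delta_D\gtrsim\delta y^{-C}$ on $A$.
\end{corollary}

\begin{proof}
For every $\epsilon>0$, the maximum of $u_D-\epsilon y$ on $A$ is attained on $K$.
\end{proof}

\section{Construction of currents}

Fix $m\ge1$. An {\it $m$-barrier of depth $N$} consists of a Stein open set $D\Subset M\cap\{y<3N\}$ and a compact set $A\subset D$ such that
\begin{itemize}
\item $A$ has the local maximum property in $\{y>N^{1/4}\}$;
\item $\delta_D\ge N^{-m}$ on $A$;
\item $A$ contains a ball of radius $N^{-m}$ whose centre has depth $N$.
\end{itemize}
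We shall prove that the depths of $m$-barriers are bounded (Th.~\ref{th:barrier}). Until then, $(A,D)$ is an $m$-barrier and $N$ is large. The exponents in $N^{\pm O(1)}$ depend only on $m$ and on the data of Section~2. In particular, they do not depend on the parameter $s$ below.

\begin{theorem}\label{th:current}
For $0<s<1$, there are a smoothly bounded open set $G\Subset D\cap\{y>N^{1/4}\}$, a K\"ahler form $\Theta$ on $\overline G$, and a smooth $g\ge0$ on $\overline G$ which vanishes on $\partial G$, with the following properties.
\begin{description}
\item[\rm(1)] $\delta_D\ge N^{-O(1)}$ on $G$, and $\int_G\Theta\wedge\omega\le N^{O(1)}$.
\item[\rm(2)] If $g\Theta$ is extended by zero, then $dd^c(g\Theta)=\mu-\nu$. Here $\nu$ is a smooth probability measure on the ball in $A$, and $\mu$ is a probability measure on $\partial G$ with $\mu\{y\ge2N^{1/4}\}\le3s$.
\item[\rm(3)] $\int g\,d\nu\le s^{-2}N^{O(1)}$.
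\end{description}
\end{theorem}

We use the theorem of Guan and Li \cite[Th.~1.1]{GL}. On a compact complex surface with smooth boundary, not necessarily pseudoconvex, consider the equation $(dd^c\psi)^2=\Omega$, where $\Omega$ is a smooth positive volume form. If there is a smooth strictly psh subsolution, then there is a smooth strictly psh solution with the same boundary values.

\begin{proof}[Proof of Th.~\ref{th:current}]
Put $\varphi=(u_D-\max_Au_D)_+$ and choose $G$ so that
$$
\{\varphi\le1,\ y\ge2N^{1/4}\}\subset G\Subset\{\varphi<2,\ y>N^{1/4}+1\}.
$$
By Th.~\ref{th:oka}, $\delta_D\ge N^{-O(1)}$ on $G$. There is also a smoothly bounded $B\Subset D\cap\{y>N^{1/4}\}$ which contains an $N^{-O(1)}$-neighbourhood of $G$ and on which $\varphi\le N^{O(1)}$.

The function $\rho=1-\ell/N$ has values in $(0,1)$ on $D$, and $dd^c\rho\gtrsim N^{-3}\omega$. Richberg's approximation theorem, applied to $\varphi+s\rho/2$, gives a smooth strictly psh $u$ with $\varphi\le u\le\varphi+s$ on $\overline B$. For $k=1,2$, solve
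$$
(dd^c\psi_k)^2=(ks\,dd^c\rho)^2\ \text{ on }B,\qquad \psi_k=u+ks\rho\ \text{ on }\partial B.
$$
The comparison principle gives $\varphi\le\psi_1\le\psi_2\le\psi_1+s\le N^{O(1)}$. By the local maximum property, $\psi_1\le2s$ on $A\cap\overline B$. Put $\Theta=dd^c\psi_1$. Integration by parts on small balls proves (1).

Choose $\nu$ with density at most $N^{O(1)}$, and solve the linear Dirichlet problem $dd^cg\wedge\Theta=-\nu$ on $G$, with $g=0$ on $\partial G$. Since $\Theta$ is closed, $dd^c(g\Theta)=\mu-\nu$ for a probability measure $\mu$ on $\partial G$. The inequality between the arithmetic and geometric means gives $dd^c\psi_2\wedge\Theta\ge2\Theta^2$. Therefore
$$
\int(\varphi-s)\,d\mu\le\int(2\psi_1-\psi_2)\,d\mu\le\int(2\psi_1-\psi_2)\,d\nu\le2s .
$$
As $\varphi\ge1$ on $\partial G\cap\{y\ge2N^{1/4}\}$, we obtain (2).

To prove (3), integrate $dg$ in a logarithmic chart along parallel real half-lines which start in the ball and on which $y\to\infty$. This gives $\int g\,d\nu\le N^{O(1)}\int_G|dg|\,\omega^2$. The least eigenvalue of $\Theta$ is at least $\det\Theta/\operatorname{tr}\Theta$, and $\det\Theta\gtrsim s^2N^{-6}$. By (1) and the Cauchy--Schwarz inequality,
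$$
\Big(\int g\,d\nu\Big)^2\le s^{-2}N^{O(1)}\int_Gdg\wedge d^cg\wedge\Theta=s^{-2}N^{O(1)}\int g\,d\nu.\qedhere
$$
\end{proof}

We keep only the component of $G$ which contains the ball, so we may assume that $E$ is connected. Put
$$
\Phi(t)=t(s+t)^{-1/10},\qquad Z=\Phi(g)\Theta,\qquad f(h)=\int_{y\ge h}Z\wedge\theta .
$$
The function $\Phi$ is increasing and concave, and
\begin{equation}\label{Phi}
|\Phi(t)-t^{9/10}|\le s^{9/10},\qquad \Phi'(t)\asymp(s+t)^{-1/10},\qquad
(\Phi')^2\lesssim|\Phi''|(\Phi+s^{9/10}).
\end{equation}
We have $dd^cZ=s^{-1/10}\mu-\nu_Z$, where
$$
\nu_Z=\Phi'(g)\nu+|\Phi''(g)|\,dg\wedge d^cg\wedge\Theta .
$$
Call a quantity {\it negligible}, and denote it by $\mathcal N$, if it is at most $s^{9/10}N^{O(1)}$. If $b$ is smooth, $0\le b\le N^{O(1)}$ on $G$, and $b=0$ where $y\le2N^{1/4}$, then
\begin{equation}\label{test}
\int Z\wedge dd^cb+\int b\,d\nu_Z\le\mathcal N .
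\end{equation}
By approximation, we may also use convex functions of smooth functions here. If $|db|\lesssim1/y$, then (\ref{Phi}) and the Cauchy--Schwarz inequality give
\begin{equation}\label{cross}
|\Phi'(g)\,db\wedge d^cg\wedge\Theta|\lesssim\nu_Z+(Z+s^{9/10}\Theta)\wedge\gamma .
\end{equation}

\begin{lemma}\label{lem:mass}
For $h\ge N^{1/3}$ we have $\int_{y\ge h}(Z\wedge\gamma+\nu_Z)\lesssim f(ch)/h+\mathcal N$.
\end{lemma}

\begin{proof}
Let $\Psi(0)=0$ and $\Psi'(t)=(1-h/(2t))_+$. Let $y'$ be $y$ or one of the functions $y+y_k$. Then $y'\asymp y$ and
$$
dd^c\Psi(y')\ge\Psi''(y')\,dy'\wedge d^cy'-C\Psi'(y')\,\theta .
$$
For $t\ge h$ we have $\Psi(t)\gtrsim h$ and $\Psi''(t)=h/(2t^2)$. Apply (\ref{test}) to $\Psi(y')$ and add over all choices of $y'$.
\end{proof}

We now select a depth at which $f$ decays regularly. By Th.~\ref{th:current}(3) and Jensen's inequality, $\int\Phi'(g)\,d\nu\ge s^{1/5}N^{-O(1)}$. So the lemma gives $f(cN)\ge s^{1/5}N^{-O(1)}-\mathcal N$. Fix $s=N^{-m_1}$, with $m_1\ge12$ so large that $f(cN)\ge s^{1/4}$ and that the negligible terms in the finitely many estimates of this paper are at most $s^{1/2}$. Since $\int g\Theta\wedge\theta=\int y\,d(\nu-\mu)\le3N$ and $\Phi(g)\le1+g$, we also have $f(1)\le N^{O(1)}$.

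Let $\alpha\ge4$ be a large number, independent of $N$, and let $H\in[1,3N]$ maximize $h^\alpha f(h)$. The bounds just obtained show that, for large $\alpha$ and $N$,
$$
H\ge N^{1/2},\qquad f(H)\ge(c/3)^\alpha s^{1/4},\qquad f(h)\le(H/h)^\alpha f(H)\quad(h\ge1).
$$
From now on, $O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$ with $m$ and $\alpha$ fixed. {\it The constants in $\lesssim$ remain independent of $\alpha$.} Negligible terms are $O(N^{-3}f(H))$. For fixed $\lambda>0$ and $0\le p\le3$, summation over dyadic depths gives
\begin{equation}\label{tail}
\begin{aligned}
\int_{y\ge\lambda H}y^p\,Z\wedge\theta&\lesssim\lambda^{p-\alpha}H^pf(H),\\
\int_{y\ge\lambda H}y^p(Z\wedge\gamma+\nu_Z)&\lesssim(c\lambda)^{p-1-\alpha}H^{p-1}f(H).
\end{aligned}
\end{equation}

\section{Masses along fibres}

Let $\chi$ be a smooth convex function with $\chi(t)=t_+$ for $|t|\ge1$. In the bidisc of the corner $E_i\cap E_j$, put $\tau_{j,x}=dd^c\chi(y_j-x)$ for $x\ge4$. This is the pull-back of a probability measure on $E_i$. Let $\kappa(t)$ be $t_+^{1/20}$ times a fixed smooth cut-off function of $tH^{-9/10}$, equal to $0$ below $1/2$ and to $1$ above $1$. For $a,x\ge5$ we define
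$$
I_{ij}(a,x)=\int\kappa(y_i-a)\,Z\wedge\tau_{j,x},\qquad \Sigma=H^{1/20}f(H),
$$
where the integral is taken over the bidisc.

\begin{theorem}\label{th:masses}
There are constants $\varepsilon_1,\Lambda>0$, depending only on the data of Section~2, such that the following hold for large $N$.
\begin{description}
\item[\rm(1)] $I_{ij}(a,x)\lesssim2^{-\alpha}\Sigma$ if $a+x\ge\Lambda H$.
\item[\rm(2)] $I_{ij}(a,x)\gtrsim\Sigma$ if $\epsilon H\le a+x\le\varepsilon_1H$.
\item[\rm(3)] $I_{ji}(x,a)\lesssim I_{ij}(a,x)+2^{-\alpha}\Sigma$ if $\epsilon H\le a,x\le H/\epsilon$.
\end{description}
In {\rm(2)} and {\rm(3)}, $\epsilon>0$ is any fixed number. The implied constants depend on $\epsilon$ but not on $\alpha$.
\end{theorem}

\begin{proof}
Each part comes from a choice of test function in (\ref{test}).

(1) Take $b=(y+\chi(y_j-x)-h)_+^{21/20}$ with $h=c(a+x)$. Here $c$ is so small that $y\ge2h$ on $\{y_i\ge a\}\cap\supp\tau_{j,x}$. We have $y+\chi(y_j-x)\asymp y$ and $dd^c(y+\chi(y_j-x))\ge\tau_{j,x}-C\theta$. Hence
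\begin{equation}\label{upper}
\int_{y_i\ge a}y^{1/20}Z\wedge\tau_{j,x}\lesssim\int_{y\ge c(a+x)}y^{1/20}Z\wedge\theta+\mathcal N .
\end{equation}
Now (1) follows from (\ref{tail}). We also note that $\int_{y_i\ge a}Z\wedge\tau_{j,x}=O(f(H))$ whenever $a\gtrsim H$.

(2) The integral of the smooth form $dd^cy_k$ over $E_l$ is $E_k\cdot E_l$. Let $d(k)$ be the distance from $E_k$ to $E_i$ in the dual graph, and put $y^*=\sum c^{\,d(k)}y_k$. If $c$ is small, then $dd^cy^*$ has positive integral over every $E_k$ with $k\ne i$. Choose $C_1>0$ so that $dd^cy^*+C_1\tau_{j,4}$ has positive integral over $E_i$. For each $k$, choose a smooth $b_k$ on $M$ such that $dd^c(y^*+b_k)$, with $C_1\tau_{j,4}$ added when $k=i$, pulls back on $E_k$ to a positive constant multiple of $\theta$.

In the bidisc put
$$
T=\chi(y_j-4)-2\chi(y_j-x)+\chi(y_j-2x+4).
$$
This vanishes unless $3\le y_j\le2x-3$, and we extend it by zero. Let $\vartheta_k$ be a smooth function of the ratios $y_l/y$ which equals $1$ where $y_l\le cy$ for all $l\neq k$, and vanishes unless $y_l\le2cy$ for all $l\ne k$. Put $w=y^*+C_1T+\sum\vartheta_kb_k$. For large $y$ we have $w\asymp y$. The estimates for smooth forms in Section~2 give
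$$
dd^cw\ge c\theta-2C_1\tau_{j,x}-C\gamma
$$
away from the face $y_i=2$ of the bidisc.

Take $b=\chi(w-C_2(a+x))$. If $C_2$ is large, then $b$ vanishes near the part of $\supp T$ where $y_i\le2(a+x)$. In particular, $b$ is smooth. From (\ref{test}) and (\ref{tail}) we get
$$
f(C_3(a+x))\lesssim\int_{y_i\ge2(a+x)}Z\wedge\tau_{j,x}+O(f(H)/H).
$$
On the region of integration, $\kappa(y_i-a)\ge(\epsilon H)^{1/20}$. So (2) holds with $\varepsilon_1=1/C_3$.

(3) Put $\xi_1=y_i-a$ and $\xi_2=y_j-x$. For small $\eta>0$, consider the continuous function
$$
b_0=\begin{cases}
(\xi_1+(\xi_1)_++\eta\xi_2)_+^{21/20},&\xi_2\ge0,\\
(2\xi_1+\xi_2/\eta)_+^{21/20},&\xi_2\le0.
\end{cases}
$$
It is convex on each half-plane. Its distributional Hessian is at least
$$
c_\eta(\xi_2)_+^{1/20}\delta_0(\xi_1)\,d\xi_1^2-C_\eta(\xi_1)_+^{1/20}\delta_0(\xi_2)\,d\xi_2^2 ,
$$
where $\delta_0$ is the Dirac measure. Convolve $b_0$ with $\chi''(\xi_1)\chi''(\xi_2)$. Then multiply by a cut-off function of $(y_i+y_j)/H$ which is $1$ below $\lambda$ and $0$ above $2\lambda$. We first fix $\lambda$ large, and then $\eta$ so small that the resulting function $b$ is supported in $\{y_i,y_j\ge\epsilon H/2\}$.

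Apply (\ref{test}) to $b$. The terms with derivatives of the cut-off function are $\lesssim H^{21/20}\gamma$ and are supported in $\{y\ge c\lambda H\}$. By (\ref{tail}) they contribute $\lesssim2^{-\alpha}\Sigma$. By (\ref{upper}), the part of $I_{ji}(x,a)$ where $y_i+y_j\ge\lambda H$ has the same bound. Finally, replacing the mollified weight $t_+^{1/20}$ by $\kappa(t)$ causes an error $O(H^{9/200}f(H))=o(\Sigma)$. This proves (3).
\end{proof}

\section{Plurisuperharmonic fibre integrals}

\begin{theorem}\label{th:barrier}
For every $m$, the depths of $m$-barriers are bounded.
\end{theorem}

For the proof we realize the masses $I_{ij}$, up to small errors, as values of plurisuperharmonic functions. This requires holomorphic fibrations. A chart along $E_i$ induces a chart of the normal bundle of $E_i$, which lets us compare the two spaces.

\begin{lemma}\label{lem:tube}
For small $c$, the set $\{y_i>1/c,\ y_k<cy_i\text{ for }k\ne i\}$ has an injective holomorphic map into the normal bundle of $E_i$ which differs from the identity by $O(e^{-y_i/2})$ in logarithmic charts.
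\end{lemma}

\begin{proof}
Near $E$, take a small transversal disc through each $E_k$ with $k\ne i$, disjoint from $E_i$. Let $\Delta$ be the sum of the components adjacent to $E_i$ and a large multiple of these discs. It has positive degree on every component of $E$, so it is relatively ample. The normal eigenvalue maps the sheaf of vector fields vanishing on $E_i$ onto $\O_{E_i}$. Twist this map by $\O(n\Delta)$ with $n$ large. By the relative Serre vanishing theorem, the section $1$ lifts to a neighbourhood of $E$.

We obtain a vector field which, in coordinates with $E_i=\{z=0\}$, has the form
$$
z\partial_z+z(za\,\partial_z+b\,\partial_w).
$$
The functions $a,b$ are holomorphic except for poles of order at most $n$ along the adjacent components. On the set in the lemma, with $2c$ in place of $c$, this field equals $\partial/\partial\log z+O(e^{-y_i/2})$. Its backward flow $F_{-t}$ therefore exists for all $t\ge0$ on a unit neighbourhood of the original set, and the errors along it are integrable. The limit of $e^tF_{-t}$, with multiplication in the normal direction, is holomorphic and has the stated estimate. By Cauchy's estimates it is $C^1$-close to the identity, hence injective.
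\end{proof}

By Rouch\'e's theorem, the image contains the corresponding set with a smaller $c$.

We now choose constants $\varepsilon_0$ small, $\Lambda_0$ large, and then $\varepsilon_2$ much smaller than $\varepsilon_0$, all independent of $\alpha$. The slab $S=\{\varepsilon_0H\le y\le(\Lambda_0+1)H\}$ is covered by the {\it sectors}
$$
R_i=S\cap\{y_k\le4\varepsilon_2H\text{ for }k\neq i\},\qquad
R_{ij}=S\cap\{y_i,y_j\ge\varepsilon_2H\},
$$
where we take one ordering $(i,j)$ for each corner. Let $q$ lie in a sector $R=R_i$ or $R_{ij}$. If $q$ is in the bidisc of $E_i\cap E_j$ and $y_j(q)\ge5$, we put $I_R(q)=I_{ij}(y_i(q),y_j(q))$. At the remaining points of $R_i$ we put $I_R(q)=I_{ij}(y_i(q),5)$, for a fixed adjacent $E_j$. The sum of the two arguments is $\asymp y(q)$. So we can choose $\varepsilon_0$ and $\Lambda_0$ such that Th.~\ref{th:masses} gives
\begin{equation}\label{I}
\begin{gathered}
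I_R\gtrsim\Sigma\ \text{ where }y\le2\varepsilon_0H,\qquad
I_R\lesssim2^{-\alpha}\Sigma\ \text{ where }y\ge\Lambda_0H,\\
I_R+2^{-\alpha}\Sigma\asymp I_{R'}+2^{-\alpha}\Sigma\ \text{ on }R\cap R'.
\end{gathered}
\end{equation}

Each sector comes with a projection $\pi$ to an open set $Y\subset E_i$. For $R_i$ it is given by Lemma~\ref{lem:tube}, and $Y$ is $E_i$ minus the discs $\{y_j\ge5\varepsilon_2H\}$. For $R_{ij}$ it is the coordinate $z_j$, and $Y=\{\varepsilon_2H/2<y_j<CH\}$. Choose $c_1$ so that $y_i\ge4c_1H$ on the sector; for $R_i$ we take $c_1\asymp\varepsilon_0$. The part of $\{y_i>c_1H/2\}$ over $Y$ is then identified with an open subset of a line bundle over $Y$. Two points $p,q$ in the same fibre have a well-defined ratio $q/p\in\C^*$. A {\it horizontal disc} is one on which the fibre coordinate of a chart is constant.

Give $Y$ the metric $\omega_Y$ induced by $\theta+\sum_{k\ne i}dy_k\wedge d^cy_k$. Then $Y$ is a cylinder of length $\asymp H$, or a fixed compact piece with such cylinders attached. Its positive Green function is at most $\log_+(1/\dist)+O(H)$.

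Let $\lambda_1,\lambda_2$ be probability measures on $Y$ with densities at most $N^{O(1)}$. Suppose that both are supported in a set of bounded diameter at distance $\gtrsim H$ from $\partial Y$. Then every continuous $J\ge0$ satisfies
\begin{equation}\label{mean}
\Big|\int J\,d(\lambda_1-\lambda_2)\Big|=O(\log N)\Big(\|dd^cJ\|+H^{-2}\int_YJ\,\omega_Y\Big),
\end{equation}
where $\|\cdot\|$ is the total variation. Indeed, $\lambda_1-\lambda_2$ has a potential of size $O(\log N)$ which tends exponentially to constants along the ends. We cut it off over a length $\asymp H$ and integrate by parts.

\begin{lemma}\label{lem:Q}
Let $r=N^{-O(1)}$ be small. For each sector $R$ there is a function $Q_R\ge0$, defined at the points within distance $3$ of $R$ and at distance more than $r$ from $G$, such that $-Q_R$ is psh. If $q\in R$, then the mean of $Q_R$ over any horizontal disc of radius $r$ in this set, within distance $2$ of $q$, is $I_R(q)+o(\Sigma)$, uniformly in $q$ and the disc.
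\end{lemma}

\begin{proof}
Let $\zeta$ be the square of a smooth cut-off function of $y_i/H$, equal to $0$ for $y_i\le c_1H$ and to $1$ for $y_i\ge2c_1H$. Let $\beta=(\log N)^2$. For $p\in G$ in the fibre of $q$, put
$$
V=\big(\beta+\log|1-q/p|\big)^{1/2}\ge1,\qquad W(g,V)=V\Phi(g/V),
$$
and define
$$
Q^0(q)=\int_{\pi^{-1}(\pi(q))}\zeta\,W(g,V)\,\Theta .
$$
The function $W$ is jointly concave and increasing in $g$ and $V$. Moreover,
$$
VW_V\le W\le V\Phi(g),\qquad W_g\lesssim V\Phi'(g).
$$

Let $q$ run through a local holomorphic section of $\pi$. Then $V^2$ is a pluriharmonic function of $p$, so $dd^cV=-dV\wedge d^cV/V$. Since $dd^cg\wedge\Theta\le0$, concavity gives
$$
dd^cW\wedge\Theta\le-\frac{W_V}{V}\,dV\wedge d^cV\wedge\Theta\qquad\text{on }G.
$$
In $dd^c(\zeta W)\wedge\Theta$, this negative term absorbs $2W_V\,d\zeta\wedge d^cV\wedge\Theta$ at the cost of $W\zeta^{-1}d\zeta\wedge d^c\zeta\wedge\Theta$. On $\supp d\zeta$ we have $V\le\beta$. The contribution of $\partial G$ is $\zeta s^{-1/10}\mu$. Using (\ref{cross}) and $d\Theta=0$, we find that $dd^cQ^0\le\lambda$ along the section, where
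$$
\lambda=\pi_*\Big(\zeta s^{-1/10}\mu+C\beta\,\mathbf 1_{\supp d\zeta}\big(\nu_Z+(Z+s^{9/10}\Theta)\wedge\gamma\big)\Big).
$$
This measure on $Y$ does not depend on the section. By (\ref{tail}), its mass is $O(\beta f(H)/H)$.

Let $Q_R$ be $Q^0$ plus the pull-back of the positive Green potential of $\lambda$. It is lower semicontinuous and superharmonic along all local sections, so $-Q_R$ is psh. The mean of the added potential over a disc of radius $r$ is $O(\beta f(H))=o(\Sigma)$.

It remains to compute the mean of $Q^0$. Write $I_R(q)=I_{ij}(a,x)$. At the points of the disc, we have
$$
W=V^{1/10}\Phi(g)+O(Vs^{9/10}),\qquad V^{1/10}=\kappa(y_i-a)+O(H^{9/200}).
$$
Hence, apart from a term with negligible mean, $Q^0=J_1+O(H^{9/200})J_2$, where
$$
J_1=\pi_*(\kappa(y_i-a)Z),\qquad J_2=\pi_*(\zeta Z).
$$
Over $Y$ we have $y\lesssim H+(y_i-a)_+$. Thus $|\kappa^{(k)}(y_i-a)|\lesssim H^{k/10}y^{1/20-k}$ for $k\le2$. Expanding $dd^c(\kappa Z)$ and $dd^c(\zeta Z)$, and using (\ref{cross}) and (\ref{tail}), we get
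\begin{align*}
\|dd^cJ_1\|+H^{-2}\int_Y J_1\,\omega_Y&=O(H^{-4/5}\Sigma),\\
\|dd^cJ_2\|+H^{-2}\int_Y J_2\,\omega_Y&=O(H^{-1}f(H)).
\end{align*}
By (\ref{mean}), we may therefore replace the mean over the disc by the integral against the measure $\tau_{j,x}$ on $E_i$. The pull-back of this measure by $\pi$ differs from the form $\tau_{j,x}$ by $O(e^{-cH})$. So the mean of $J_1$ is $I_{ij}(a,x)+o(\Sigma)$, and by (\ref{upper}) the mean of $J_2$ is $O(f(H))$. Since $9/200<1/20$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Th.~\ref{th:barrier}]
Suppose that there are $m$-barriers of arbitrarily large depth. Let $F$ be the complement in $M\setminus E$ of the Stein set $\{p\in D\,;\,u_D(p)<N^{m_2}\}$. It has the local maximum property. If $m_2$ is large, then Th.~\ref{th:oka} and Th.~\ref{th:current}(1) show that $F$ is at distance at least $N^{-O(1)}$ from $G$. They also show that each point of $F$ is within distance $o(1)$ of a point outside $D$, and that $F$ contains a ball of radius $N^{-O(1)}$ about that point.

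Apply Lemma~\ref{lem:Q} with $r$ much smaller than these quantities. For every $q\in F\cap R$ we obtain
\begin{equation}\label{two}
Q_R(q)\ge I_R(q)-o(\Sigma),\qquad Q_R(q')\le I_R(q)+o(\Sigma)
\end{equation}
for some $q'\in F$ within distance $1$ of $q$. The first inequality is the mean value inequality on a disc centred at $q$. For the second we use a disc contained in $F$.

The set $F$ meets the level $\{y=\Lambda_0H\}$. Indeed, $F$ contains all points of depth at least $3N$. The maximum of the strictly psh function $-y$ on $F\cap\{y\ge\Lambda_0H\}$ must therefore be attained on that level.

Choose smooth functions $\eta_R$ of the ratios $y_k/H$, with values in $[-2C_1,0]$, such that $\eta_R\le-C_1$ on the boundary of $R$ relative to $S$. We require $\eta_{R_i}=0$ where $y_k\le3\varepsilon_2H$ for all $k\ne i$, and $\eta_{R_{ij}}=0$ where $y_i,y_j\ge2\varepsilon_2H$. Then every point of $S$ lies in a sector whose function $\eta_R$ vanishes on a unit neighbourhood of that point. Put
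$$
v_R=-\log\Big(1+\frac{2^\alpha Q_R}{\Sigma}\Big)+\eta_R-C_2\big(\ell-\min_S\ell\big)-C_3\frac yH .
$$
We fix $C_1$ large compared with the constant in the last relation of (\ref{I}). By (\ref{ell}), we can then fix $C_2$ so that every $v_R$ is strictly psh for all $C_3\ge0$. The oscillation of $\ell$ on $S$ is $\lesssim1$.

Let $v_R(q)$ be the maximum over all sectors $R$ and all $q\in F\cap R$. By (\ref{I}) and (\ref{two}), applied at a point of $F$ of depth $\Lambda_0H$, this maximum is at least $-C-C_3\Lambda_0-o(1)$. Within distance $2$ of the deep end of $S$, all values are at most $-C_3(\Lambda_0+1)+o(1)$. Within distance $2$ of the other end, they are at most $C-\alpha\log2$. Here $C$ is independent of $C_3$ and $\alpha$. We fix $C_3$ large and then $\alpha$ large. For large $N$, the point $q$ is then at distance more than $2$ from both ends of $S$.

Suppose that $q$ lies on the boundary of $R$ relative to $S$. Take a sector $R'$ with $\eta_{R'}=0$ near $q$, and let $q'$ be the point given by (\ref{two}) for $R'$. By (\ref{I}) and the choice of $C_1$, we have $v_{R'}(q')>v_R(q)$, which is impossible. So $q$ is an interior point of $R$. This contradicts the local maximum property of $F$.
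\end{proof}

\section{Hulls in singular surfaces}

\begin{theorem}\label{th:main}
Let $X\subset\C^n$ be a normal Stein surface, let $U\Subset X$ be open, and let $\varepsilon>0$. There is a constant $C=C(X,U,\varepsilon)$ such that
$$
d_D(\widehat K_D)\ge\exp\big(-C\,d_D(K)^{-\varepsilon}\big)
$$
for every Stein open set $D\subset U\setminus\Sing X$ and every nonempty compact $K\subset D$.
\end{theorem}

\begin{proof}
We regard $D$ as a subset of $M\setminus E$. Put $\delta=\min(1,d_D(K))$. On $K$ we have $\delta_D\ge2c\delta$ and $y\lesssim\log(2/\delta)$. For $0\le t\le c\delta$, let $K_t$ be the closed $t$-neighbourhood of $K$ with respect to $\omega$. Let $A_t$ be its hull in $D$, and put $N(t)=\max_{A_t}y<\infty$. Fix an integer $k\ge1/\varepsilon$. We claim that $N(0)\le C_k\delta^{-1/k}$ for some constant $C_k$.

Suppose that this fails for a large $C_k$. We use the argument of Borel's growth lemma. Starting from $t=0$, replace $t$ by $t'=t+2N(t)^{-2k}$ as long as $N(t')>2N(t)$. The steps add up to at most $4N(0)^{-2k}\le c\delta$, and $N(c\delta)$ is finite. So the process stops. We obtain $t$ such that
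$$
N(t+2d)\le2N,\qquad\text{where }N=N(t)\ge N(0),\quad d=N^{-2k}.
$$

Let $D'\Subset D\cap\{y<3N\}$ be a Stein neighbourhood of $A_{t+2d}$. By Cor.~\ref{cor:sep}, we have $\delta_{D'}\ge N^{-m}$ on $A_{t+d}$, where $m$ depends only on $k$ and the data of Section~2. In the same way, every Stein neighbourhood of $A_{t+d}$ in $D$ contains the $N^{-m}$-neighbourhood of $A_t$. The set $A_{t+d}$ is the intersection of these Stein neighbourhoods, so it contains a ball of radius $N^{-m}$ centred at depth $N$. Finally, $y\lesssim k\log N$ on $K_{t+d}$. Thus $(A_{t+d},D')$ is an $m$-barrier of depth $N\ge C_k$. For large $C_k$ this contradicts Th.~\ref{th:barrier}, and the claim is proved.

Let $p\in\widehat K_D$. We have $y(p)\le C_k\delta^{-1/k}$, and $\delta_D(p)\gtrsim\delta y(p)^{-C}$ by Cor.~\ref{cor:sep}. So the $\theta$-distance from $p$ to the complement of $D$, which contains $E$, is $\gtrsim\delta e^{-Cy(p)}$. By \L ojasiewicz's inequality, $|\sigma(p)-\sigma(q)|$ is bounded below by a constant times a power of the distance from $(p,q)$ to the union of the diagonal and $E\times E$. Hence the Euclidean distance from $p$ to $X\setminus D$ is $\gtrsim(\delta e^{-y(p)})^{C}$. The theorem follows.
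\end{proof}

\begin{corollary}\label{cor:null}
Let $X,U,\varepsilon$ be as above, and let $f_1,\dots,f_l\in\O(X)$ have no common zero outside $\Sing X$. There is a constant $C$ such that, for all $D$ and $K$ as in Th.~\ref{th:main}, there are $a_1,\dots,a_l\in\O(D)$ with
$$
\sum a_if_i=1,\qquad\max_K|a_i|\le\exp\big(C\,d_D(K)^{-\varepsilon}\big).
$$
\end{corollary}

\begin{proof}
We keep the notation of the last proof. By the theorem, $A_{c\delta}$ has a Stein neighbourhood $D'\subset D$ on which $y\le C\delta^{-\varepsilon}$. For a large constant $C_1$, the weight $e^{C_1y}$ makes the metric induced by $\theta$ on the anticanonical bundle positively curved on $M\setminus E$. Also $\sum|f_i|\gtrsim e^{-Cy}$. Skoda's division theorem \cite{Sk} therefore gives a solution on $D'$ whose $L^2$ norm is at most $\exp(C\delta^{-\varepsilon})$. The mean value inequality gives a bound of the same form on $K$.

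By Cartan's Theorem B, there is also a solution on $D$. The difference of the two is a section of the coherent sheaf of relations among the $f_i$. We approximate it on $\widehat K_D$ by global sections of that sheaf.
\end{proof}

\begin{corollary}\label{cor:union}
In a Stein space of dimension two, the union $\Omega$ of an increasing sequence of Stein open sets $\Omega_j$ is Stein.
\end{corollary}

\begin{proof}
A complex space is Stein if and only if the normalization of its reduction is Stein \cite{GR,N}. So we may assume that the ambient space is a normal surface. By \cite{AN}, it is enough to show that $\Omega\cap U$ is Stein, where $U$ is a small Stein neighbourhood of a point of $\partial\Omega$ and contains no other singular point. We may thus assume that $\Omega\subset U\setminus\Sing X$.

Let $K\subset\Omega$ be compact, and write $\widehat K_j$ for its hull in $\Omega_j$. By Th.~\ref{th:main}, these hulls lie in one compact subset of $\Omega$, hence in some $\Omega_k$. For $j\ge k$, the Oka--Weil theorem approximates each function in $\O(\Omega_k)$ on $\widehat K_j$ by functions in $\O(\Omega_j)$. It follows that $\widehat K_j=\widehat K_k$.

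So $\Omega$ is exhausted by compact sets which are $\O(\Omega_j)$-convex for all large $j$. Successive approximation along this exhaustion shows that they are $\O(\Omega)$-convex. Hence $\Omega$ is Stein.
\end{proof}

In Section 5 we used that the current $Z$ and the set $F$ lie in one and the same surface. Th.~\ref{th:main} itself depends on this.

\begin{example}\label{ex}
Let $X$ be obtained by contracting the zero section of a negative line bundle over the elliptic curve $\C^*/\langle2\rangle$. Its regular part is covered by $(\C^*)^2$. In suitable coordinates, the logarithm of the norm is $\rho=\log|z|+\lambda(\log|w|)^2$, with $\lambda>0$. The logarithmically convex Reinhardt domains
$$
D_N=\big\{(w,z)\,;\,\rho<0,\ \big|\log|z|+N\big|<\sqrt N\big\}
$$
are Stein Riemann domains over a fixed bounded part of $X\setminus\Sing X$. Let $K_N=\{|z|=e^{-N},\ \rho=-1\}$.

Along a short path of length $r$ in $X$, lifted from a point of $K_N$, both $\rho$ and $\log|w|$ change by $O(r)$. So $\log|z|$ changes by $O(r\sqrt N)$. Hence every point of $K_N$ is the centre of a schlicht ball in $D_N$ whose radius is independent of $N$. But the hull of $K_N$ contains the annulus $\{z=e^{-N},\ \rho\le-1\}$. The points $(1,e^{-N})$ of these annuli project to a sequence which tends to the singular point. Thus their boundary distance tends to zero.
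\end{example}

We do not expect the modulus in Th.~\ref{th:main} to be optimal.

\begin{question}
For which normal surface singularities can $\exp(-C\,d_D(K)^{-\varepsilon})$ be replaced by a constant times a power of $d_D(K)$?
\end{question}

\end{document}
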